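\documentclass[12pt, reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[left=30mm, right=30mm, top=20mm, bottom=20mm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{rkintro}{Remark}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\MM}{\mathbb{M}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Pol}{Pol}
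\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\Comm}{Comm}

\numberwithin{equation}{section}

\begin{document}

\title[Kazhdan groups with the same Cayley graph]{Uncountably many Kazhdan groups with the same Cayley graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{Keywords: Property (T), Measure equivalence, Quasi-isometry, Non-uniform lattices, Complexes of groups}

\thanks{Mathematics Subject Classification 2020: 20F65, 22D55, 22E40, 37A20}

\begin{abstract}
	We construct continuum many groups with property (T) which are pairwise not virtually isomorphic but have isomorphic Cayley graphs. All of them are measure equivalent to one hyperbolic group. They form a Chabauty-continuous family of non-uniform lattices of constant covolume in the automorphism group of a $2$-dimensional $\mathrm{CAT}(-1)$ complex. In particular, Wang's finiteness theorem and Chabauty local rigidity fail for non-uniform lattices in Kazhdan groups.
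\end{abstract}

\maketitle

\section{Introduction}

Two countable groups are called \emph{virtually isomorphic} if they become isomorphic after passing to subgroups of finite index and to quotients by finite normal subgroups. Quasi-isometry and measure equivalence are the two classical weakenings of this notion. Groups with isomorphic Cayley graphs are quasi-isometric, and lattices in the same second countable locally compact group are measure equivalent (cf.\ \cite{Fu11}). For both relations one would like to know how many virtual isomorphism classes a single equivalence class can contain.

For groups with Kazhdan's property (T) one expects a countable answer. Connes has shown in \cite{Co80} that the von Neumann algebra of a Kazhdan group which is \emph{ICC} (i.e.\ all non-trivial conjugacy classes are infinite) has countable fundamental group. By a result of Popa \cite{Po07}, only countably many ICC Kazhdan groups can have the same von Neumann algebra. Ioana \cite{Io11} has proved that only countably many amplifications of an ergodic equivalence relation with property (T) come from free group actions. Furman's rigidity theorem \cite{Fu99} implies that the measure equivalence class of a lattice in a simple Lie group of higher rank contains only countably many virtual isomorphism classes. This leads to the question whether the same holds for every Kazhdan group. The purpose of this paper is to show that it does not, even for hyperbolic groups, and to settle the corresponding questions for quasi-isometry and for lattices.

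\subsection*{Quasi-isometry and measure equivalence}

Our first result deals with both relations at once.

\begin{thmintro}\label{Main theorem: groups}
	There exist a connected locally finite graph $\mathcal{G}$, a hyperbolic group $\Lambda$ with property (T) and a family of $2^{\aleph_0}$ groups, no two of which are virtually isomorphic, such that every member $\Gamma$ of the family satisfies the following:
	\begin{enumerate}[label=(\alph*)]
		\item $\Gamma$ has property (T), is ICC and is acylindrically hyperbolic;
		\item $\mathcal{G}$ is isomorphic to a Cayley graph of $\Gamma$;
		\item $\Gamma$ is measure equivalent to $\Lambda$.
	\end{enumerate}
	Moreover, any two members of the family admit orbit equivalent essentially free probability measure preserving actions.
\end{thmintro}

\begin{rkintro}
	Dyubina \cite{Dy00} observed that different wreath products can have isomorphic Cayley graphs. Uncountable families of quasi-isometric groups have been obtained from central extensions by Minasyan, Osin and Witzel \cite{MOW21} and, in the torsion-free case, by Vankov \cite{Va25}. Neither mechanism is available for Theorem \ref{Main theorem: groups}: a non-trivial wreath product with infinite acting group does not have property (T), and an ICC group has trivial center. In the opposite direction, it is known that Kazhdan groups fall into $2^{\aleph_0}$ measure equivalence classes (cf.\ \cite{ITD25}, \cite{FFS26} and the references therein).
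\end{rkintro}

\subsection*{Lattices in Kazhdan groups}

By Wang's finiteness theorem \cite{Wa72}, a connected simple Lie group which is not locally isomorphic to $\SL_2(\mathbb{R})$ or $\SL_2(\mathbb{C})$ has only finitely many conjugacy classes of lattices of bounded covolume. Farb, Hruska and Thomas have asked for the covolumes of lattices in the automorphism group of a non-positively curved polyhedral complex, and for the number of lattices of a given covolume (cf.\ \cite[Problem 36]{FHT11} and the discussion following it). For trees \cite{FH06} and for right-angled buildings \cite{Th06} there can be uncountably many commensurability classes of non-uniform lattices of the same covolume. These examples come from graphs of groups, and the ambient groups do not have property (T).

Two positive results are known. Gelander and Levit have proved that a uniform lattice in the isometry group of a proper, cocompact and geodesically complete $\mathrm{CAT}(0)$ space is \emph{Chabauty locally rigid}, i.e.\ all closed subgroups which are sufficiently close to it in the Chabauty topology are uniform lattices isomorphic to it (cf.\ \cite{GL18}). Caprace and Le Boudec have shown that in a Kazhdan group with discrete amenable radical every closed subgroup which is sufficiently close to a lattice, uniform or not, is again a lattice (cf.\ \cite[Theorem G]{CLB19}). The next theorem shows that in the non-uniform case these nearby lattices can be very different from each other. We identify the Cantor set $2^{\NN}$ with the set of subsets of $\NN$.

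\begin{thmintro}\label{Main theorem: lattices}
	There exist a locally finite, geodesically complete, $2$-dimensional $\mathrm{CAT}(-1)$ simplicial complex $X$ and subgroups $\Gamma_A \leq \Aut(X)$, $A \in 2^{\NN}$, such that the following hold:
	\begin{enumerate}[label=(\alph*)]
		\item $\Aut(X)$ has property (T) and contains a uniform lattice $\Lambda$;
		\item the $\Gamma_A$ are non-uniform lattices in $\Aut(X)$ and all have the same covolume;
		\item the map $A \mapsto \Gamma_A$ is continuous for the Chabauty topology;
		\item for each $A$ there are only countably many $B$ such that $\Gamma_A$ and $\Gamma_B$ are virtually isomorphic.
	\end{enumerate}
	In particular, $\Aut(X)$ contains $2^{\aleph_0}$ commensurability classes of lattices of one covolume, and every $\Gamma_A$ is a Chabauty limit of lattices which are not virtually isomorphic to it.
\end{thmintro}

\begin{rkintro}
	The groups in Theorem \ref{Main theorem: groups} are taken from Theorem \ref{Main theorem: lattices}. None of them is finitely presented, since finite presentability is a quasi-isometry invariant and there are only countably many finitely presented groups. Our method does not change the covolume, and we do not know whether a totally disconnected Kazhdan group can have lattices with uncountably many different covolumes.
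\end{rkintro}

\subsection*{Overview}

In Section \ref{Section: Preliminaries} we introduce the complexes we work with. They are unions of cones over a fixed finite graph. Section \ref{Section: T} contains a criterion for property (T), which is a variant of the spectral criterion of \.Zuk \cite{Zu96} and Ballmann--\'Swi\k{a}tkowski \cite{BS97}. In Section \ref{Section: Base} we use parahoric subgroups of $\SL_d(\FF_p(\!(t)\!))$ to construct a $\mathrm{CAT}(-1)$ complex $Y$ with a uniform and a non-uniform lattice.

In Section \ref{Section: Twisting} we attach a vector space to every vertex of $Y$, and we glue adjacent vector spaces along planes by means of transvections. The transvections can be prescribed freely on infinitely many orbits of edges, and different choices give different lattices. The main point is that the resulting complex does not depend on this choice (cf.\ Proposition \ref{Proposition: untwisting}). We construct the required isomorphism one vertex at a time, as in the uniqueness theorems for polygonal complexes of \'Swi\k{a}tkowski \cite{Sw98} and Haglund \cite{Ha02}, and each step is a Lagrange interpolation. Property (T) survives because a polynomial of small degree has few zeros. Polynomials of small degree have also been used as local data on $2$-complexes, for error-correcting codes, by Dinur, Liu and Zhang \cite{DLZ23}.

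\section{Preliminaries}\label{Section: Preliminaries}

\subsection*{$\Theta$-complexes}

\begin{convention}
	Throughout, $\Theta$ denotes the incidence graph of a generalized quadrangle of order $(8, 8)$. This is a connected, bipartite, $9$-regular graph of girth $8$ with $1170$ vertices and $5265$ edges, and its adjacency eigenvalues are $\pm 9$, $\pm 4$ and $0$ (cf.\ \cite[Section 6.5]{BCN89}). We orient each edge of $\Theta$ from its point to its line. We let $D$ be the simplicial cone over $\Theta$. Each triangle of $D$ is given the metric of the hyperbolic triangle with angle $\pi/4$ at the apex and angle $\pi/3$ at the other two corners.
\end{convention}

\begin{definition}
	A \emph{$\Theta$-complex} is a connected, locally finite simplicial complex $X$ together with a simplicial map $X \to D$, called the \emph{type map}, such that the following holds: the closed star of every preimage of the apex is mapped isomorphically onto $D$, and $X$ is the union of these stars. The stars are called \emph{tiles} and the preimages of the apex are called \emph{centers}. We equip $X$ with the induced piecewise hyperbolic metric.

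	The words \emph{vertex} and \emph{edge} will only refer to the simplices of $X$ lying over $\Theta$. Edges are oriented by means of the type map. For a tile $C$ and an edge $\epsilon$ of $\Theta$ we denote the edge of $C$ of type $\epsilon$ by $C_{\epsilon}$. We call $X$ \emph{admissible} if it is simply connected and if any two distinct edges with a common vertex lie in at most one common tile.
\end{definition}

The link of a center is $\Theta$, with edges of length $\pi/4$. The link $\Lk(v)$ of a vertex $v$ is the incidence graph between the edges and the tiles containing $v$, with edges of length $\pi/3$. If $X$ is admissible, then $\Lk(v)$ has girth at least $6$. Thus admissible $\Theta$-complexes are $\mathrm{CAT}(-1)$ by the link condition (cf.\ \cite[II.5.4 and II.5.6]{BH99}). Note that $D$ itself is an admissible $\Theta$-complex.

\begin{lemma}\label{Lemma: ordering}
	Let $X$ be an admissible $\Theta$-complex and let $v_0 \neq v$ be vertices. Then there exists a tile which contains every edge $\{v, v'\}$ with $d(v_0, v') \leq d(v_0, v)$.
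\end{lemma}
\begin{proof}
	Let $\xi \in \Lk(v)$ be the direction from $v$ to $v_0$. There is a tile $C$ at distance at most $\pi/3$ from $\xi$ in $\Lk(v)$. Let $e = \{v, v'\}$ be an edge which is not contained in $C$. As $\Lk(v)$ is bipartite, $e$ is at distance at least $\pi$ from $C$ and hence at distance at least $2\pi/3$ from $\xi$. Thus the angle at $v$ between $v_0$ and $v'$ is obtuse. As $X$ is $\mathrm{CAT}(0)$, we infer $d(v_0, v') > d(v_0, v)$.
\end{proof}

\subsection*{Developments}

Let $Y$ be an admissible $\Theta$-complex. A \emph{system of groups} over $Y$ consists of a group $U$, a group $G_e$ for each edge $e$, a group $G_v$ for each vertex $v$, and injective homomorphisms $U \to G_e \to G_v$ for $v \in e$. We require that the images have finite index and that the composition $U \to G_v$ does not depend on $e$. Attaching $U$ to every simplex which contains a center, we obtain a simple complex of groups over $Y$ in the sense of \cite[Chapter II.12]{BH99}. We denote its direct limit by $\widehat{G}$ and its development by $\widehat{Y}$. The tiles, edges and vertices of $\widehat{Y}$ are the pairs $(gU, C)$, $(gG_e, e)$ and $(gG_v, v)$ with $g \in \widehat{G}$.

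We will use the following result (cf.\ \cite[Theorem II.12.28]{BH99}): if all local developments of a simple complex of groups over a simply connected, piecewise hyperbolic simplicial complex with finitely many shapes have curvature at most $-1$, then the local groups embed in the direct limit and the development is $\mathrm{CAT}(-1)$.

\begin{lemma}\label{Lemma: development}
	Suppose that $G_e \cap G_{e'} = U$ holds in $G_v$ whenever $e \neq e'$ are edges at $v$ which lie in a common tile. Then the local groups embed in $\widehat{G}$ and $\widehat{Y}$ is an admissible $\Theta$-complex. The tiles containing the vertex $(G_v, v)$ are the pairs $(gU, C)$ with $g \in G_v$ and $v \in C$.
\end{lemma}
\begin{proof}
	Consider two tiles $(gU, C)$ and $(g'U, C')$ of the local development at $v$ which have two distinct edges at $v$ in common. These edges lie over distinct edges $e, e'$ of $Y$. Then $C = C'$ by the admissibility of $Y$, and $g^{-1}g' \in G_e \cap G_{e'} = U$. Thus the two tiles coincide, and the link in the local development at $v$ has girth at least $6$. The link at a center is $\Theta$. Hence all local developments have curvature at most $-1$, and the result quoted above applies. As geodesics in $\widehat{Y}$ are unique, a simplex of $\widehat{Y}$ is determined by its corners. Thus $\widehat{Y}$ is simplicial and the claim follows.
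\end{proof}

\subsection*{Lattices}

For a $\Theta$-complex $X$ we let $\Aut(X)$ be the group of type preserving automorphisms of $X$. It is locally compact and second countable with respect to pointwise convergence. If $\Gamma \leq \Aut(X)$ has finite tile stabilizers, we define
\[ \mass(\Gamma) := \sum_{C} \frac{1}{\vert \Gamma_C \vert}, \]
where $C$ runs through representatives of the $\Gamma$-orbits of tiles. Such a group is a uniform lattice if and only if the sum has finitely many terms. Suppose that $\Aut(X)$ contains a uniform lattice. Then, by Serre's formula, the covolume of $\Gamma$ is $\mass(\Gamma)$ times a constant which does not depend on $\Gamma$ (cf.\ \cite[Section 1.5]{BL01}).

Recall that a locally compact group has property (T) if and only if a given lattice in it does, that property (T) passes to quotients, and that discrete Kazhdan groups are finitely generated (cf.\ \cite[Theorems 1.7.1, 1.3.4 and 1.3.1]{BHV08}).

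\subsection*{Correlation}

Let $x$ and $x'$ be random variables with finitely many values. Their \emph{maximal correlation} $\cor(x, x')$ is the smallest $\delta \geq 0$ such that
\[ \bigl\vert \EE\bigl( F(x) \overline{F'(x')} \bigr) \bigr\vert \leq \delta \Vert F \Vert \Vert F' \Vert \]
holds for all complex functions $F, F'$ of mean zero. Here $\Vert \cdot \Vert$ is the $L^2$-norm. Applying this to coordinates, we obtain the same inequality for functions with values in a Hilbert space. For arbitrary complex functions we have
\begin{equation}\label{Equation: mixing}
	\bigl\vert \EE\bigl( F(x) \overline{F'(x')} \bigr) \bigr\vert \leq \vert \EE F \vert \, \vert \EE F' \vert + \cor(x, x') \Vert F \Vert \Vert F' \Vert.
\end{equation}

\begin{lemma}\label{Lemma: subspaces}
	Let $p$ be a prime, let $1 \leq k < k' \leq d-1$ and let $W \subseteq W'$ be a uniformly distributed pair of nested subspaces of $\FF_p^d$ of dimensions $k$ and $k'$. Then $\cor(W, W') \leq p^{-1/2}$.
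\end{lemma}
\begin{proof}
	Let $W''$ be a random subspace of dimension $k+1$ between $W$ and $W'$. Given $W''$, the subspaces $W$ and $W'$ are independent. Thus $\cor(W, W') \leq \cor(W, W'')$ and we can assume $k' = k+1$.

	Put $[m] := (p^m-1)/(p-1)$ and let $M$ be the inclusion matrix between subspaces of dimensions $k$ and $k+1$. Then $MM^{T} - [d-k] I$ is the adjacency matrix of the Grassmann graph of $k$-dimensional subspaces. By \cite[Theorem 9.3.3]{BCN89}, its two largest eigenvalues are $p[k][d-k]$ and $p^2[k-1][d-k-1] - 1$. Hence the two largest eigenvalues of $MM^{T}$ are $[k+1][d-k]$ and $p[k][d-k-1]$. Their quotient is $\cor(W, W')^2$, and it is at most $1/p$ because $[m+1] \geq p[m]$.
\end{proof}

\section{A criterion for property (T)}\label{Section: T}

The following invariant is a version of the angle between subgroups used in \cite{DJ02} and \cite{EJ10}.

\begin{definition}
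	Let $X$ be a $\Theta$-complex, let $v$ be a vertex of type $\theta$ and let $C$ be a uniformly distributed tile containing $v$. We let $\delta(v)$ be the maximum of $\cor(C_{\epsilon}, C_{\epsilon'})$ over all pairs of distinct edges $\epsilon, \epsilon'$ of $\Theta$ at $\theta$. We define $\delta(X) := \sup_v \delta(v)$.
\end{definition}

\begin{lemma}\label{Lemma: vertex inequality}
	Let $v$, $\theta$ and $C$ be as above, and let $f$ be a function from the set of edges at $v$ to a Hilbert space such that $\sum_{\epsilon \ni \theta} \EE f(C_{\epsilon}) = 0$. Then
	\[ \EE \Bigl\Vert \frac{1}{9} \sum_{\epsilon \ni \theta} f(C_{\epsilon}) \Bigr\Vert^2 \leq \Bigl( \frac{1}{9} + \delta(X) \Bigr) \cdot \frac{1}{9} \sum_{\epsilon \ni \theta} \EE \Vert f(C_{\epsilon}) \Vert^2. \]
\end{lemma}
\begin{proof}
	Subtracting from each $f(C_{\epsilon})$ its mean does not change the left hand side and does not increase the right hand side. Thus we can assume that all means vanish. With $s_{\epsilon}^2 := \EE \Vert f(C_{\epsilon}) \Vert^2$, the left hand side is at most
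	\[ \frac{1}{81} \Bigl( \sum_{\epsilon} s_{\epsilon}^2 + \delta(X) \sum_{\epsilon \neq \epsilon'} s_{\epsilon} s_{\epsilon'} \Bigr) \leq \frac{1 + 8\delta(X)}{81} \sum_{\epsilon} s_{\epsilon}^2. \qedhere \]
\end{proof}

\begin{theorem}\label{Theorem: T}
	Let $X$ be a $\Theta$-complex with $\delta(X) < 1/6$. Then every uniform lattice $\Lambda \leq \Aut(X)$ has property (T).
\end{theorem}
\begin{proof}
	We put $\kappa := 1/9 + \delta(X)$, so that $2\kappa < 5/9$. For a $\Lambda$-invariant function $\phi$ on the set of pairs $(v, C)$, where $v$ is a vertex of the tile $C$, we define
	\[ \MM(\phi) := \sum_{C \bmod \Lambda} \frac{1}{\vert \Lambda_C \vert} \sum_{v \in C} \phi(v, C) = \sum_{v \bmod \Lambda} \frac{1}{\vert \Lambda_v \vert} \sum_{C \ni v} \phi(v, C). \]
	Thus inequalities between values of $\MM$ can be checked either tile by tile or vertex by vertex.

	Let $\pi$ be a unitary representation of $\Lambda$ on $\mathcal{H}$. The equivariant maps from the set of vertices of $X$ to $\mathcal{H}$ form a Hilbert space with scalar product $\langle F, F' \rangle := \MM( \langle F(v), F'(v) \rangle )$. For such a map $F$ we define
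	\[ \Delta_C F(v) := \frac{1}{9} \sum_{v'} \bigl( F(v) - F(v') \bigr) \qquad \text{and} \qquad E_C F(v) := \frac{1}{9} \sum_{v'} \Vert F(v) - F(v') \Vert^2, \]
	where $v'$ runs through the nine vertices of $C$ which are adjacent to $v$. We let $\Delta F(v)$ be the average of $\Delta_C F(v)$ over the tiles $C \ni v$. Then $\Delta$ is a bounded operator and we have
	\[ \langle \Delta F, F \rangle = \MM\bigl( \langle \Delta_C F(v), F(v) \rangle \bigr) = \tfrac{1}{2} \MM\bigl( E_C F(v) \bigr). \]
	In particular, $\Delta$ is positive and its kernel consists of constant maps.

	On each tile, $\Delta_C$ is the normalized Laplacian of $\Theta$, whose non-zero eigenvalues are at least $5/9$. Hence
	\[ \MM\bigl( \Vert \Delta_C F(v) \Vert^2 \bigr) \geq \tfrac{5}{9} \langle \Delta F, F \rangle. \]
	At each vertex $v$ we apply Lemma \ref{Lemma: vertex inequality} to $f(\{v, v'\}) := F(v) - F(v') - \Delta F(v)$. As $\Delta F(v)$ is the mean of $F(v) - F(v')$, this yields
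	\[ \EE \Vert \Delta_C F(v) \Vert^2 - \Vert \Delta F(v) \Vert^2 \leq \kappa \, \EE\bigl( E_C F(v) \bigr), \]
	and hence $\MM( \Vert \Delta_C F(v) \Vert^2 ) \leq \Vert \Delta F \Vert^2 + 2\kappa \langle \Delta F, F \rangle$. We conclude $\Delta^2 \geq (5/9 - 2\kappa) \Delta$. Thus the spectrum of $\Delta$ does not meet the open interval $(0, 5/9 - 2\kappa)$.

	Now suppose that $\pi$ has almost invariant unit vectors $\xi_n$. Let $v_1, \ldots, v_r$ represent the $\Lambda$-orbits of vertices, and let $F_n$ be the equivariant map whose value at $v_i$ is the average of $\xi_n$ over the finite group $\Lambda_{v_i}$. Then $\Vert F_n \Vert$ is bounded away from $0$ and $\langle \Delta F_n, F_n \rangle \to 0$. Hence $0$ lies in the spectrum of $\Delta$. As it is isolated, it is an eigenvalue, and $\pi$ has a non-zero invariant vector.
\end{proof}

\section{The base complex}\label{Section: Base}

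\begin{convention}
	For the rest of this paper we let $d := 1170$, we fix a prime $p > 10^8$, and we put $L := \SL_d(\FF_p(\!(t)\!))$ and $\FF := \FF_{p^2}$.
\end{convention}

\subsection*{A system of groups over $D$}

We index the $d$ vertices of a chamber of the Bruhat--Tits building of $L$ by the vertices of $\Theta$, and we denote their stabilizers by $P_{\theta}$. These compact open subgroups generate $L$. For an edge $\epsilon = \{\theta, \theta'\}$ of $\Theta$ we put $P_{\epsilon} := P_{\theta} \cap P_{\theta'}$. Let $I := \bigcap_{\theta} P_{\theta}$ be the Iwahori subgroup and let $U$ be its unique Sylow pro-$p$ subgroup. For each $\theta$ there is a surjective reduction map $P_{\theta} \to \SL_d(\FF_p)$ with the following properties:
\begin{itemize}
	\item $I$ and $U$ are the preimages of the groups of upper triangular and upper unitriangular matrices, respectively;
	\item for $\epsilon \ni \theta$ the group $P_{\epsilon}$ is the preimage of the stabilizer of $\langle e_1, \ldots, e_k \rangle$ for some $1 \leq k \leq d-1$, and different edges give different values of $k$.
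\end{itemize}

Let $T := \FF_p^2$. For the edges $\epsilon$ of $\Theta$ we choose pairwise distinct $1$-dimensional subspaces $T_{\epsilon} \leq T$ and pairwise distinct scalars $a_{\epsilon} \in \FF_p$. We put $Q_{\theta} := P_{\theta} \times T$ and $Q_{\epsilon} := P_{\epsilon} \times T_{\epsilon}$, and we identify $U$ with $U \times \{0\}$. We define
\[ H := \Bigl( \bigoplus_{k=1}^{d-1} \textstyle\bigwedge^k \FF_p^d \Bigr) \otimes (\FF_p \oplus T) \qquad \text{and} \qquad h := \Bigl( \displaystyle\sum_{k=1}^{d-1} e_1 \wedge \cdots \wedge e_k \Bigr) \otimes (1, 0) \in H. \]
The group $Q_{\theta}$ acts on $H$ as follows: $P_{\theta}$ acts on the first factor via the reduction map, and $\tau \in T$ acts on the second factor via $(a, x) \mapsto (a, x + a\tau)$.

\begin{lemma}\label{Lemma: vector h}
	Let $\theta$ be a vertex of $\Theta$.
	\begin{enumerate}[label=(\alph*)]
		\item The stabilizer of $h$ in $Q_{\theta}$ is $U$.
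		\item For each $s \in \FF_p^*$ there exists $d_s \in I$ with $d_s h = sh$.
		\item For each character $\chi \neq 1$ of $H$, the set $\{ g \in Q_{\theta} \mid \chi(gh) = 1 \}$ has normalized Haar measure at most $2d/p$.
	\end{enumerate}
\end{lemma}
\begin{proof}
	Suppose that the image of $g \in Q_{\theta}$ in $\SL_d(\FF_p)$ has columns $g_1, \ldots, g_d$ and that its $T$-component is $\tau$. Then
	\[ gh = \Bigl( \sum_{k=1}^{d-1} g_1 \wedge \cdots \wedge g_k \Bigr) \otimes (1, \tau). \]
	This equals $h$ if and only if $\tau = 0$ and the matrix is upper unitriangular, which proves $(a)$. For $(b)$ we take a preimage of $\mathrm{diag}(s, 1, \ldots, 1, s^{-1})$.

	For $(c)$ we write $\ker \chi = \ker \ell$ with a non-zero linear form $\ell$ on $H$. Then $\ell(gh)$ is a polynomial of degree at most $d$ in the coordinates of $g_1, \ldots, g_{d-1}$ and $\tau$. It is not the zero polynomial, because the minors which occur are linearly independent. By the Schwartz--Zippel lemma it vanishes on a proportion of at most $d/p$ of all tuples $(g_1, \ldots, g_{d-1}, \tau)$. A random element of $Q_{\theta}$ gives the uniform distribution on the tuples for which $g_1, \ldots, g_{d-1}$ are linearly independent. These make up at least half of all tuples, and the claim follows.
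\end{proof}

\begin{definition}\label{Definition: Y}
	We put $R_{\theta} := H \rtimes Q_{\theta}$. For $\epsilon \ni \theta$ we define
	\[ \iota_{\epsilon}: Q_{\epsilon} \to R_{\theta}, \quad g \mapsto \bigl( a_{\epsilon}(h - gh), g \bigr). \]
	This is the inclusion followed by conjugation with $a_{\epsilon} h$, and it restricts to the inclusion on $U$. Thus $U \to Q_{\epsilon} \to R_{\theta}$ is a system of groups over $D$. We denote its direct limit by $\widehat{L}$ and its development by $Y$. The projections $R_{\theta} \to Q_{\theta}$ induce a surjective homomorphism $\rho: \widehat{L} \to L \times T$, which is the inclusion on $U$.
\end{definition}

\begin{lemma}\label{Lemma: Y admissible}
	The complex $Y$ is an admissible $\Theta$-complex, and $\widehat{L}$ acts faithfully on it.
\end{lemma}
\begin{proof}
	Let $\epsilon \neq \epsilon'$ be edges at $\theta$. If $\iota_{\epsilon}(g) = \iota_{\epsilon'}(g')$, then $g = g'$ and $(a_{\epsilon} - a_{\epsilon'})(h - gh) = 0$. Hence $g \in U$ by Lemma \ref{Lemma: vector h}$(a)$, and Lemma \ref{Lemma: development} applies.

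	The kernel of the action is contained in $U$. Thus $\rho$ maps it isomorphically onto a normal subgroup of $L$ which is contained in $U$. Proper normal subgroups of $L$ are central, the order of the center of $L$ divides $p-1$, and $U$ is a pro-$p$ group. Hence the kernel is trivial.
\end{proof}

\subsection*{Correlations in $Y$}

\begin{lemma}\label{Lemma: delta Y}
	We have $\delta(Y) \leq 1/7$.
\end{lemma}
\begin{proof}
	Let $\epsilon \neq \epsilon'$ be edges of $\Theta$ at $\theta$. By Lemma \ref{Lemma: development} we have to estimate the maximal correlation of $r\iota_{\epsilon}(Q_{\epsilon})$ and $r\iota_{\epsilon'}(Q_{\epsilon'})$, where $r = (y, g)$ is a Haar random element of $R_{\theta}$.

	We first consider $gQ_{\epsilon}$ and $gQ_{\epsilon'}$. Their $T$-components are independent of each other and of their $P_{\theta}$-components, because $T = T_{\epsilon} \oplus T_{\epsilon'}$. Their $P_{\theta}$-components form a random pair of nested subspaces. Thus Lemma \ref{Lemma: subspaces} yields
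	\begin{equation}\label{Equation: Q}
		\cor(gQ_{\epsilon}, gQ_{\epsilon'}) \leq p^{-1/2}.
	\end{equation}

	For $b \in Q_{\epsilon}$ we have $(y, g) \iota_{\epsilon}(b) = (y + a_{\epsilon} gh - a_{\epsilon} gbh, gb)$. Hence the coset $r\iota_{\epsilon}(Q_{\epsilon})$ corresponds to the pair $(y + a_{\epsilon} gh, gQ_{\epsilon})$, and the same holds for $\epsilon'$. Therefore functions of the two cosets have Fourier expansions
	\[ F = \sum_{\chi} \chi(y + a_{\epsilon} gh) \phi_{\chi}(g) \qquad \text{and} \qquad F' = \sum_{\chi} \chi(y + a_{\epsilon'} gh) \phi_{\chi}'(g), \]
	where $\chi$ runs through the characters of $H$, and where $\phi_{\chi}$ and $\phi_{\chi}'$ are right invariant under $Q_{\epsilon}$ and $Q_{\epsilon'}$, respectively. We have $\Vert F \Vert^2 = \sum_{\chi} \Vert \phi_{\chi} \Vert^2$, similarly for $F'$, and
	\[ \EE\bigl( F \overline{F'} \bigr) = \sum_{\chi} J_{\chi}, \qquad \text{where} \quad J_{\chi} := \EE\Bigl( \chi\bigl( (a_{\epsilon} - a_{\epsilon'}) gh \bigr) \phi_{\chi}(g) \overline{\phi_{\chi}'(g)} \Bigr). \]
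	Suppose that $F$ and $F'$ have mean zero. By the Cauchy--Schwarz inequality it suffices to show $\vert J_{\chi} \vert \leq \frac{1}{7} \Vert \phi_{\chi} \Vert \Vert \phi_{\chi}' \Vert$ for all $\chi$. For $\chi = 1$ this follows from \eqref{Equation: Q}, as $\phi_1$ and $\phi_1'$ have mean zero.

	Now let $\chi \neq 1$. We can assume that $\phi := \phi_{\chi}$ and $\phi' := \phi_{\chi}'$ have norm $1$. Let $Z := \{ g \in Q_{\theta} \mid \chi(gh) = 1 \}$ and $\sigma := 2d/p$. The elements $d_s$ from Lemma \ref{Lemma: vector h}$(b)$ lie in $Q_{\epsilon} \cap Q_{\epsilon'}$. We replace $g$ by $gd_s$ and average over $s \in \FF_p^*$. This replaces the first factor in $J_{\chi}$ by $1$ on $Z$ and by $-1/(p-1)$ outside $Z$. Hence
	\[ \vert J_{\chi} \vert \leq \frac{1}{p-1} + \EE\bigl( 1_Z \vert \phi \vert \vert \phi' \vert \bigr). \]
	Let $S$ be the union of those cosets $gQ_{\epsilon}$ in which $Z$ has relative measure greater than $\sigma^{1/2}$. By Lemma \ref{Lemma: vector h}$(c)$ the measure of $S$ is at most $\sigma^{1/2}$. Thus \eqref{Equation: mixing} and \eqref{Equation: Q} give
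	\[ \EE\bigl( 1_S \vert \phi \vert \vert \phi' \vert \bigr) \leq \EE\bigl( 1_S \vert \phi \vert \bigr) + p^{-1/2} \leq \sigma^{1/4} + p^{-1/2}. \]
	As $\phi$ is constant on the cosets $gQ_{\epsilon}$, we also have $\EE( 1_{Z \setminus S} \vert \phi \vert \vert \phi' \vert ) \leq \Vert 1_{Z \setminus S} \phi \Vert \leq \sigma^{1/4}$. Using $p > 10^8$ we conclude
	\[ \vert J_{\chi} \vert \leq \frac{1}{p-1} + p^{-1/2} + 2 \Bigl( \frac{2340}{p} \Bigr)^{1/4} < \frac{1}{7}. \qedhere \]
\end{proof}

\subsection*{Colors and lattices}

The following proposition, together with Lemmas \ref{Lemma: Y admissible} and \ref{Lemma: delta Y}, is all that we will need about $Y$.

\begin{proposition}\label{Proposition: Y}
	There exist a map $\col$ from the set of edges of $Y$ to $\FF$, an element $\alpha_0 \in \FF$ and subgroups $\Lambda_Y, \Gamma_Y \leq \Aut(Y)$ preserving $\col$ such that the following hold:
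	\begin{enumerate}[label=(Y\arabic*)]
		\item\label{Y1} Distinct edges of a tile have distinct colors.
		\item\label{Y2} Let $v$ be a vertex of type $\theta$, let $\epsilon \ni \theta$ and let $C$ be a uniformly distributed tile containing $v$. Then $\col(C_{\epsilon})$ takes each value with probability at most $1/p$.
		\item\label{Y3} $\Lambda_Y$ is a uniform lattice in $\Aut(Y)$.
		\item\label{Y4} $\Gamma_Y$ has finite tile stabilizers and finite mass, and it has infinitely many orbits on the set of edges of color $\alpha_0$.
	\end{enumerate}
\end{proposition}
\begin{proof}
	Let $\tau: \widehat{L} \to T$ be the second component of $\rho$. We define the color of the edge $(gQ_{\epsilon}, \epsilon)$ to be the pair $(\epsilon, \tau(g) + T_{\epsilon})$. There are $5265p \leq \vert \FF \vert$ such pairs, and we identify them with distinct elements of $\FF$. Then \ref{Y1} is clear, and \ref{Y2} holds because $\tau$ maps $R_{\theta}$ onto $T$. The kernel of $\tau$ preserves the colors.

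	Let $\Delta \leq L$ be a lattice and put $\widehat{\Delta} := \rho^{-1}(\Delta \times \{0\}) \leq \ker \tau$. The set of tiles of $Y$ is $\widehat{L}/U$. Thus $\rho$ identifies the $\widehat{\Delta}$-orbits of tiles with $(\Delta \backslash L / U) \times T$. Moreover, it maps the stabilizer of the tile $gU$ isomorphically onto $(\Delta \times \{0\}) \cap \rho(g) U \rho(g)^{-1}$, which is finite. Hence
	\[ \mass(\widehat{\Delta}) = p^2 \, \mathrm{vol}(\Delta \backslash L) / \mathrm{vol}(U) < \infty, \]
	and there are finitely many orbits of tiles if $\Delta$ is uniform.

	The group $L$ contains a uniform lattice by \cite{BoHa78}, and we let $\Lambda_Y$ be the corresponding subgroup of $\widehat{L}$. We let $\Gamma_Y$ be the subgroup corresponding to the non-uniform lattice $\Delta = \SL_d(\FF_p[t^{-1}])$. Finally, let $\alpha_0 := (\epsilon, T_{\epsilon})$ for some edge $\epsilon$ of $\Theta$. Then $\rho$ maps the set of $\Gamma_Y$-orbits of edges of color $\alpha_0$ onto $\Delta \backslash L / P_{\epsilon}$, which is infinite.
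\end{proof}

\section{Twisted lattices}\label{Section: Twisting}

\subsection*{Systems of vector spaces over $Y$}

Let $\Pol_m$ be the space of polynomials over $\FF$ in one variable of degree at most $m$, and let $V := \Pol_9^* \oplus \Pol_1^*$. For $\alpha \in \FF$ we let $w(\alpha) \in \Pol_9^*$ and $z(\alpha) \in \Pol_1^*$ be the evaluations at $\alpha$, and we put $V(\alpha) := \FF w(\alpha) \oplus \FF z(\alpha) \leq V$.

\begin{lemma}\label{Lemma: V}
	\begin{enumerate}[label=(\alph*)]
		\item For $\alpha \neq \beta$ we have $V(\alpha) \cap V(\beta) = 0$.
		\item A non-trivial character of $V$ is trivial on $V(\alpha)$ for at most $9$ values of $\alpha$.
		\item There is a homomorphism $\Pol_8 \to \mathrm{GL}(V)$, $u \mapsto S_u$, such that for all $\alpha \in \FF$ we have
		\[ S_u w(\alpha) = w(\alpha) + u(\alpha) z(\alpha) \qquad \text{and} \qquad S_u z(\alpha) = z(\alpha). \]
	\end{enumerate}
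\end{lemma}
\begin{proof}
	Evaluations at two distinct points are linearly independent on $\Pol_1$ and on $\Pol_9$. This proves $(a)$. A non-trivial character of $V$ is the composition of a non-zero $\FF$-linear form on $V$ with a non-trivial character of $\FF$. The linear form is a pair $(f_1, f_2) \in \Pol_9 \oplus \Pol_1$, and the character is trivial on $V(\alpha)$ if and only if $f_1(\alpha) = f_2(\alpha) = 0$. This proves $(b)$. For $(c)$ we let $u^*: \Pol_9^* \to \Pol_1^*$ be the transpose of multiplication by $u$. Then $u^* w(\alpha) = u(\alpha) z(\alpha)$, and we can define $S_u(x, y) := (x, y + u^*x)$.
\end{proof}

\begin{definition}\label{Definition: twisted systems}
	\begin{enumerate}[label=(\alph*)]
		\item Let $c$ be any function from the set of edges of $Y$ to $\FF$. We define a system of groups over $Y$ as follows. The group of the tiles is trivial. The group of a vertex $v$ is a copy $V_v = \{ y_v \mid y \in V \}$ of $V$. The group of an edge $e$ from $v$ to $v'$ of color $\alpha$ is $\FF^2$, and it is embedded via
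		\[ (a, b) \mapsto \bigl( a w(\alpha) + b z(\alpha) \bigr)_v \qquad \text{and} \qquad (a, b) \mapsto \bigl( a w(\alpha) + (b + a c(e)) z(\alpha) \bigr)_{v'}. \]
		We denote the direct limit by $N_c$ and the development by $X_c$. Thus $N_c$ is the free product of the groups $V_v$ modulo the relations
		\begin{equation}\label{Equation: relation}
			\bigl( a w(\alpha) + b z(\alpha) \bigr)_v = \bigl( a w(\alpha) + (b + a c(e)) z(\alpha) \bigr)_{v'} \qquad (a, b \in \FF),
		\end{equation}
		one family for each edge $e$.

		\item We obtain a further system from the one with $c = 0$ by replacing the group of every edge of color $\alpha_0$ by the trivial group. We denote its direct limit by $N_*$ and its development by $X_*$.
	\end{enumerate}
\end{definition}

\begin{lemma}\label{Lemma: X admissible}
	The complexes $X_c$ and $X_*$ are admissible $\Theta$-complexes, and the groups $V_v$ embed in $N_c$ and in $N_*$. Moreover, we have $\delta(X_*) < 1/6$.
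\end{lemma}
\begin{proof}
	The image $V_e$ in $V$ of the group of an edge $e$ is $V(\col(e))$ or $0$. Hence the first assertion follows from \ref{Y1}, Lemma \ref{Lemma: V}$(a)$ and Lemma \ref{Lemma: development}.

	A uniformly distributed tile at the vertex $(V_v, v)$ of $X_*$ is a pair $(y, C)$, where $y \in V$ and $C \ni v$ are uniformly distributed and independent. Its edge of type $\epsilon$ is $(y + V_e, e)$ with $e = C_{\epsilon}$. Thus functions of its edges of types $\epsilon \neq \epsilon'$ have Fourier expansions
	\[ F = \sum_{\chi} \chi(y) \phi_{\chi}(C_{\epsilon}) \qquad \text{and} \qquad F' = \sum_{\chi} \chi(y) \phi_{\chi}'(C_{\epsilon'}), \]
	where $\chi$ runs through the characters of $V$, and where $\phi_{\chi}$ and $\phi_{\chi}'$ vanish on every edge $e$ for which $\chi$ is non-trivial on $V_e$. We have $\EE(F \overline{F'}) = \sum_{\chi} \EE( \phi_{\chi} \overline{\phi_{\chi}'} )$.

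	Suppose that $F$ and $F'$ have mean zero. Then so do $\phi_1$ and $\phi_1'$. For $\chi \neq 1$ the functions $\phi_{\chi}$ and $\phi_{\chi}'$ are supported on edges of at most $10$ colors, namely $\alpha_0$ and the colors from Lemma \ref{Lemma: V}$(b)$. By \ref{Y2} we infer $\vert \EE \phi_{\chi} \vert \leq (10/p)^{1/2} \Vert \phi_{\chi} \Vert$, and similarly for $\phi_{\chi}'$. Now \eqref{Equation: mixing} yields
	\[ \bigl\vert \EE( \phi_{\chi} \overline{\phi_{\chi}'} ) \bigr\vert \leq \bigl( 10/p + \delta(Y) \bigr) \Vert \phi_{\chi} \Vert \Vert \phi_{\chi}' \Vert \]
	for all $\chi$. Summing over $\chi$ and using Lemma \ref{Lemma: delta Y}, we obtain $\delta(X_*) \leq 10/p + 1/7 < 1/6$.
\end{proof}

Suppose that $\Delta \leq \Aut(Y)$ preserves $\col$ and $c$. Then $\Delta$ acts on $N_c$ via $\gamma(y_v) := y_{\gamma v}$. The tiles of $X_c$ are the pairs $(m, C)$, where $m \in N_c$ and $C$ is a tile of $Y$, and $N_c \rtimes \Delta$ acts on $X_c$ via
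\[ (m, \gamma) \cdot (m', C) := (m \gamma(m'), \gamma C). \]
The same formulas define an action of $N_* \rtimes \Delta$ on $X_*$.

\begin{lemma}\label{Lemma: semidirect}
	These actions are faithful. Their orbits of tiles correspond bijectively to the $\Delta$-orbits of tiles of $Y$, and corresponding stabilizers are isomorphic.
\end{lemma}
\begin{proof}
	Every orbit contains a tile $(1, C)$. Two such tiles $(1, C)$ and $(1, C')$ lie in the same orbit if and only if $C' \in \Delta C$, and the stabilizer of $(1, C)$ is $\Delta_C$. In particular, an element fixing all tiles lies in $\Delta$ and acts trivially on $Y$.
\end{proof}

\subsection*{Untwisting}

\begin{proposition}\label{Proposition: untwisting}
	For every function $c$ there exist polynomials $u_v \in \Pol_8$, one for each vertex $v$ of $Y$, such that
	\[ \Phi_c: N_0 \to N_c, \quad y_v \mapsto (S_{u_v} y)_v \]
	is an isomorphism. It induces an isomorphism $X_0 \to X_c$, which is given on tiles by $(m, C) \mapsto (\Phi_c(m), C)$. Moreover, the $u_v$ can be chosen in such a way that each of them depends only on the restriction of $c$ to a finite set of edges which is determined by $v$.
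\end{proposition}
\begin{proof}
	We first construct polynomials $u_v \in \Pol_8$ such that
	\begin{equation}\label{Equation: coboundary}
		u_{v'}(\col(e)) - u_v(\col(e)) = c(e)
	\end{equation}
	holds for every edge $e$ from $v$ to $v'$. As balls in $Y$ contain finitely many vertices, we can enumerate the vertices as $v_0, v_1, \ldots$ in such a way that $d(v_0, v_i)$ is non-decreasing. We put $u_{v_0} := 0$. Suppose that $u_{v_0}, \ldots, u_{v_{i-1}}$ are defined. Each edge $e$ joining $v_i$ to an earlier vertex prescribes the value of $u_{v_i}$ at $\col(e)$. By Lemma \ref{Lemma: ordering} all these edges lie in one tile. Hence there are at most $9$ of them, and their colors are pairwise distinct by \ref{Y1}. We let $u_{v_i}$ be the polynomial of least degree with the prescribed values. It lies in $\Pol_8$ and depends only on the values of $c$ on edges between $v_0, \ldots, v_i$. This proves \eqref{Equation: coboundary} and the last assertion.

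	Let $e$ be an edge from $v$ to $v'$ of color $\alpha$. By Lemma \ref{Lemma: V}$(c)$, the automorphisms $S_{u_v}$ and $S_{u_{v'}}$ transform the defining relation of $N_0$ with parameters $(a, b)$ into
	\[ \bigl( a w(\alpha) + (b + a u_v(\alpha)) z(\alpha) \bigr)_v = \bigl( a w(\alpha) + (b + a u_{v'}(\alpha)) z(\alpha) \bigr)_{v'}. \]
	By \eqref{Equation: coboundary} this is the relation \eqref{Equation: relation} of $N_c$ with parameters $(a, b + a u_v(\alpha))$. Thus the defining relations of $N_0$ are mapped bijectively onto those of $N_c$, and $\Phi_c$ is an isomorphism. It maps the subgroup attached to any simplex of $Y$ onto the subgroup attached to the same simplex. Hence it induces an isomorphism of the developments.
\end{proof}

\subsection*{Proof of the main results}

\begin{definition}\label{Definition: lattices}
	By \ref{Y4} we can enumerate the $\Gamma_Y$-orbits of edges of color $\alpha_0$ as $(O_i)_{i \in \NN}$. For $A \subseteq \NN$ we let $c_A$ be the characteristic function of $\bigcup_{i \in A} O_i$, and we abbreviate $N_A := N_{c_A}$ and $\Phi_A := \Phi_{c_A}$. We define
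	\[ X := X_0, \qquad \Lambda := N_0 \rtimes \Lambda_Y, \qquad \Pi := N_* \rtimes \Gamma_Y \qquad \text{and} \qquad \Gamma_A := N_A \rtimes \Gamma_Y. \]
	We regard $\Gamma_A$ as a subgroup of $\Aut(X)$ by means of the isomorphism $X \to X_{c_A}$ from Proposition \ref{Proposition: untwisting}. Under this identification $N_A$ becomes $N_0$.
\end{definition}

Every edge of $X$ lies in more than one tile, so $X$ has no free faces. Hence $X$ is geodesically complete (cf.\ \cite[Proposition II.5.10]{BH99}). By Lemma \ref{Lemma: semidirect} and \ref{Y3}, $\Lambda$ is a uniform lattice in $\Aut(X)$. As $X$ is $\mathrm{CAT}(-1)$, the group $\Lambda$ is hyperbolic.

\begin{lemma}\label{Lemma: Pi}
	The groups $\Lambda$ and $\Pi$ have property (T). There are surjective homomorphisms $\pi_A: \Pi \to \Gamma_A$ whose kernels are pairwise distinct.
\end{lemma}
\begin{proof}
	By Lemma \ref{Lemma: semidirect} and \ref{Y3}, the group $N_* \rtimes \Lambda_Y$ is a uniform lattice in $\Aut(X_*)$. It has property (T) by Lemma \ref{Lemma: X admissible} and Theorem \ref{Theorem: T}. Hence so do its quotient $\Lambda$ and the group $\Aut(X_*)$. By Lemma \ref{Lemma: semidirect} and \ref{Y4}, $\Pi$ is a lattice in $\Aut(X_*)$. Thus $\Pi$ has property (T) as well.

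	As $c_A$ is supported on edges of color $\alpha_0$, every defining relation of $N_*$ holds in $N_A$. The resulting surjection $N_* \to N_A$ is $\Gamma_Y$-equivariant and extends to $\pi_A$. For $i \in \NN$ we choose an edge in $O_i$, say from $v$ to $v'$, and we put $r_i := w(\alpha_0)_{v'}^{-1} \, w(\alpha_0)_v \in \Pi$. By \eqref{Equation: relation} we have $\pi_A(r_i) = z(\alpha_0)_{v'}$ if $i \in A$ and $\pi_A(r_i) = 1$ otherwise. As $V_{v'}$ embeds in $N_A$, we conclude $A = \{ i \in \NN \mid r_i \notin \ker \pi_A \}$.
\end{proof}

\begin{lemma}\label{Lemma: ICC}
	Each $\Gamma_A$ is ICC and acylindrically hyperbolic.
\end{lemma}
\begin{proof}
	The group $V_v$ fixes no edge and no tile at the vertex $(V_v, v)$ of $X$. As fixed point sets are convex, this vertex is its only fixed point. Hence $N_0$ has no fixed point in $X$ and is therefore infinite. Thus $N_0$ is an infinite normal subgroup of the hyperbolic group $\Lambda$, which is non-elementary by Lemma \ref{Lemma: Pi}. It follows that $N_0$ contains a loxodromic isometry and that its limit set is $\partial X$. As $\Gamma_A$ contains $N_0$, acts properly on $X$ and is not virtually cyclic, it is acylindrically hyperbolic by \cite[Theorem 1.2]{Os16}.

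	Suppose that $g \in \Gamma_A$ has a finite conjugacy class. Then $g$ commutes with a subgroup of finite index in $N_0$, and hence it fixes $\partial X$ pointwise. Thus $g$ acts on every geodesic line by a translation. A loxodromic isometry fixes only two boundary points, so all these translations are trivial. As $X$ is a union of geodesic lines, we infer $g = 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main theorem: lattices}]
	Assertion $(a)$ follows from Lemma \ref{Lemma: Pi}. By Lemma \ref{Lemma: semidirect} and \ref{Y4}, the group $\Gamma_A$ has infinitely many orbits of tiles, and $\mass(\Gamma_A) = \mass(\Gamma_Y) < \infty$. This proves $(b)$.

	We now show $(c)$. As a subgroup of $\Aut(X)$, the group $\Gamma_A$ consists of the elements $m \gamma_A$ with $m \in N_0$ and $\gamma \in \Gamma_Y$, where
	\[ \gamma_A (m', C) := \bigl( (\Phi_A^{-1} \gamma \Phi_A)(m'), \gamma C \bigr). \]
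	The automorphism $\Phi_A^{-1} \gamma \Phi_A$ of $N_0$ maps $y_v$ to $(S_{u_v - u_{\gamma v}} y)_{\gamma v}$. By Proposition \ref{Proposition: untwisting}, this element is a locally constant function of $A$. Hence $A \mapsto m \gamma_A$ is continuous for all $m$ and $\gamma$. Moreover, $m \gamma_A$ maps a given tile $(1, C)$ to $(m, \gamma C)$, which does not depend on $A$. Thus for every compact set $\Omega \subseteq \Aut(X)$ there are only finitely many pairs $(m, \gamma)$ with $m \gamma_A \in \Omega$ for some $A$. It follows that $\{ A \mid \Gamma_A \cap \Omega = \emptyset \}$ is open if $\Omega$ is compact, and that $\{ A \mid \Gamma_A \cap \Omega \neq \emptyset \}$ is open if $\Omega$ is open. This is the continuity asserted in $(c)$.

	For $(d)$ we fix $A$. By Lemma \ref{Lemma: Pi} the groups $\Pi$ and $\Gamma_A$ are finitely generated. In particular, the abstract commensurator $\Comm(\Gamma_A)$ is countable. Suppose that $\Gamma_B$ is virtually isomorphic to $\Gamma_A$. By Lemma \ref{Lemma: ICC}, subgroups of finite index in $\Gamma_A$ and $\Gamma_B$ have no non-trivial finite normal subgroups. Thus the two groups have isomorphic subgroups of finite index, and $\Comm(\Gamma_B) \cong \Comm(\Gamma_A)$. As $\Gamma_B$ is ICC, it embeds in $\Comm(\Gamma_B)$. Hence $\ker \pi_B$ is the kernel of a homomorphism $\Pi \to \Comm(\Gamma_A)$. There are only countably many such homomorphisms, and $\ker \pi_B$ determines $B$ by Lemma \ref{Lemma: Pi}. This proves $(d)$.

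	The last sentence of the theorem follows from $(b)$--$(d)$, since every non-empty open subset of $2^{\NN}$ has cardinality $2^{\aleph_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main theorem: groups}]
	By Theorem \ref{Main theorem: lattices}$(d)$, the groups $\Gamma_A$ fall into $2^{\aleph_0}$ virtual isomorphism classes, and we choose one group from each class. Assertion $(a)$ follows from Lemmas \ref{Lemma: Pi} and \ref{Lemma: ICC}. Assertion $(c)$ holds because $\Lambda$ and $\Gamma_A$ are lattices in $\Aut(X)$.

	We now show $(b)$. As $\Pi$ is finitely generated, there are a finite symmetric set $\Sigma \subseteq \Gamma_Y \setminus \{1\}$ and vertices $v_1, \ldots, v_k$ of $Y$ such that $\Sigma$ and $V_{v_1}, \ldots, V_{v_k}$ generate $\Pi$. Their images generate $\Gamma_A$. The corresponding Cayley graph $\mathcal{G}_A$ has vertex set $N_A \times \Gamma_Y$, and the neighbors of $(m, \gamma)$ are the vertices
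	\[ (m, \gamma s) \quad \text{with } s \in \Sigma \qquad \text{and} \qquad (my, \gamma) \quad \text{with } 1 \neq y \in V_{\gamma v_1} \cup \cdots \cup V_{\gamma v_k}. \]
	The isomorphism $\Phi_A: N_0 \to N_A$ maps each subgroup $V_v$ onto $V_v$. Hence $(m, \gamma) \mapsto (\Phi_A(m), \gamma)$ is an isomorphism from $\mathcal{G} := \mathcal{G}_{\emptyset}$ to $\mathcal{G}_A$.

	Finally, any two groups $\Gamma_A$ and $\Gamma_B$ act simply transitively on the vertices of $\mathcal{G}$. We let them act on the automorphism group of $\mathcal{G}$ by left and by right multiplication, respectively. This is a measure equivalence coupling, and the stabilizer of a vertex is a fundamental domain for both actions. A coupling with a common fundamental domain yields orbit equivalent essentially free probability measure preserving actions (cf.\ \cite[Section 2]{Fu11}).
\end{proof}

\begin{thebibliography}{MOW21}

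\bibitem[BCN89]{BCN89}
A.~E. Brouwer, A.~M. Cohen, and A.~Neumaier, \emph{Distance-regular graphs}, Springer, Berlin, 1989.

\bibitem[BH99]{BH99}
M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Grundlehren der mathematischen Wissenschaften, vol.~319, Springer, Berlin, 1999.

\bibitem[BHV08]{BHV08}
B.~Bekka, P.~de~la Harpe, and A.~Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, Cambridge, 2008.

\bibitem[BL01]{BL01}
H.~Bass and A.~Lubotzky, \emph{Tree lattices}, Progress in Mathematics, vol.~176, Birkh\"auser, Boston, 2001.

\bibitem[BoH78]{BoHa78}
A.~Borel and G.~Harder, \emph{Existence of discrete cocompact subgroups of reductive groups over local fields}, J. Reine Angew. Math. \textbf{298} (1978), 53--64.

\bibitem[B\'S97]{BS97}
W.~Ballmann and J.~\'Swi\k{a}tkowski, \emph{On $L^2$-cohomology and property (T) for automorphism groups of polyhedral cell complexes}, Geom. Funct. Anal. \textbf{7} (1997), 615--645.

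\bibitem[CLB19]{CLB19}
P.-E. Caprace and A.~Le~Boudec, \emph{Bounding the covolume of lattices in products}, Compos. Math. \textbf{155} (2019); arXiv:1805.04469.

\bibitem[Con80]{Co80}
A.~Connes, \emph{A factor of type $\mathrm{II}_1$ with countable fundamental group}, J. Operator Theory \textbf{4} (1980), 151--153.

\bibitem[DJ02]{DJ02}
J.~Dymara and T.~Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. \textbf{150} (2002), 579--627.

\bibitem[DLZ23]{DLZ23}
I.~Dinur, S.~Liu, and R.~Y. Zhang, \emph{New codes on high dimensional expanders}, preprint, 2023.

\bibitem[Dyu00]{Dy00}
A.~Dyubina, \emph{Instability of the virtual solvability and the property of being virtually torsion-free for quasi-isometric groups}, Internat. Math. Res. Notices (2000), no.~21, 1097--1101.

\bibitem[EJZ10]{EJ10}
M.~Ershov and A.~Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. \textbf{179} (2010), 303--347.

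\bibitem[FFS26]{FFS26}
F.~Fournier-Facio and R.~Sauer, \emph{Kazhdan groups of dimension $16$ with prescribed second $\ell^2$-Betti number}, arXiv:2601.00074.

\bibitem[FH06]{FH06}
B.~Farb and G.~C. Hruska, \emph{Commensurability invariants for nonuniform tree lattices}, Israel J. Math. \textbf{152} (2006), 125--142.

\bibitem[FHT11]{FHT11}
B.~Farb, G.~C. Hruska, and A.~Thomas, \emph{Problems on automorphism groups of nonpositively curved polyhedral complexes and their lattices}, Geometry, rigidity, and group actions, Univ. Chicago Press, 2011; arXiv:0803.2484.

\bibitem[Fur99]{Fu99}
A.~Furman, \emph{Gromov's measure equivalence and rigidity of higher rank lattices}, Ann. of Math. \textbf{150} (1999), 1059--1081.

\bibitem[Fur11]{Fu11}
A.~Furman, \emph{A survey of measured group theory}, Geometry, rigidity, and group actions, Univ. Chicago Press, 2011; arXiv:0901.0678.

\bibitem[GL18]{GL18}
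T.~Gelander and A.~Levit, \emph{Local rigidity of uniform lattices}, Comment. Math. Helv. \textbf{93} (2018); arXiv:1605.01693.

\bibitem[Hag02]{Ha02}
F.~Haglund, \emph{Existence, unicit\'e et homog\'en\'eit\'e de certains immeubles hyperboliques}, Math. Z. \textbf{242} (2002), 97--148.

\bibitem[Ioa11]{Io11}
A.~Ioana, \emph{Cocycle superrigidity for profinite actions of property (T) groups}, Duke Math. J. \textbf{157} (2011); arXiv:0805.2998.

\bibitem[ITD25]{ITD25}
A.~Ioana and R.~Tucker-Drob, \emph{A continuum of non-measure equivalent groups}, arXiv:2512.04531.

\bibitem[MOW21]{MOW21}
A.~Minasyan, D.~Osin, and S.~Witzel, \emph{Quasi-isometric diversity of marked groups}, J. Topol. \textbf{14} (2021); arXiv:1911.01137.

\bibitem[Osi16]{Os16}
D.~Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. \textbf{368} (2016), 851--888.

\bibitem[Pop07]{Po07}
S.~Popa, \emph{Deformation and rigidity for group actions and von Neumann algebras}, International Congress of Mathematicians, vol.~I, Eur. Math. Soc., Z\"urich, 2007, pp.~445--477.

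\bibitem[\'Swi98]{Sw98}
J.~\'Swi\k{a}tkowski, \emph{Trivalent polygonal complexes of nonpositive curvature and Platonic symmetry}, Geom. Dedicata \textbf{70} (1998), 87--110.

\bibitem[Tho06]{Th06}
A.~Thomas, \emph{Lattices acting on right-angled buildings}, Algebr. Geom. Topol. \textbf{6} (2006); arXiv:math/0508385.

\bibitem[Van25]{Va25}
V.~Vankov, \emph{Uncountably many quasi-isometric torsion-free groups}, arXiv:2511.14277.

\bibitem[Wan72]{Wa72}
H.~C. Wang, \emph{Topics on totally discontinuous groups}, Symmetric spaces, Dekker, New York, 1972, pp.~459--487.

\bibitem[\.Zuk96]{Zu96}
A.~\.Zuk, \emph{La propri\'et\'e (T) de Kazhdan pour les groupes agissant sur les poly\`edres}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{323} (1996), 453--458.

\end{thebibliography}

\end{document}
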